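\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hof}[1]{\|#1\|_{\mathrm{Hof}}}
\newcommand{\dH}{d_{\mathrm{Hof}}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Hofer's metric and the least action principle]{Hofer's metric, the $L^p$-metrics and the least action principle on surfaces}
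\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed oriented surface the Hofer norm of a Hamiltonian diffeomorphism is at most $C(\ell^{2/3}+\ell)$, where $\ell$ is its $L^1$-norm, although the corresponding Sobolev inequality for Hamiltonians is false. In the hydrodynamic case $p=2$ we show that the time-one map, with values in the Hofer completion, is continuous under weak convergence of velocity fields. Consequently the two-point problem for an ideal fluid on a closed surface always has a solution of least action, when the endpoint is understood in Hofer's metric. Every such minimizer is a single-valued weak solution of the Euler equations with constant kinetic energy, and short classical solutions are unique minimizers.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider a closed connected oriented Riemannian surface $\Sigma$ whose area form $\omega$ has total area one. Write $\G$ for the identity component of its group of area-preserving diffeomorphisms and $\Ham(\Sigma)$ for the subgroup of Hamiltonian ones. A smooth time-dependent divergence-free vector field $u=(u_t)_{t\in[0,1]}$ generates an isotopy $\phi_u^t$ with time-one map $\phi_u$. We write $\phi_H$ when $u_t$ is the Hamiltonian vector field $X_{H_t}$. The group $\Ham(\Sigma)$ carries Hofer's norm \cite{Hofer,LM} and the $L^p$-norms,
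\[
\Hof{\phi}=\inf_{\phi_H=\phi}\int_0^1\osc H_t\,dt,\qquad
|\phi|_p=\inf_{\phi_H=\phi}\int_0^1\|\nabla H_t\|_p\,dt,
\]
where $\osc=\max-\min$. The first is conjugation invariant and belongs to symplectic topology. The second comes from hydrodynamics for $p=2$, and measures the average length of a trajectory for $p=1$.

For $p>2$ the Sobolev inequality gives $\Hof{\phi}\leq C|\phi|_p$. For $p\leq 2$ it is not available, as pointed out in \cite{BS13}, and the two geometries have been studied by separate methods. Polterovich \cite{P98} proved that $\Ham(S^2)$ has infinite Hofer diameter using Lagrangian intersections, while the $L^p$ statement was obtained from braids by Brandenbursky and Shelukhin \cite{BS17}, see also \cite{ER,BMS}. For the space of equators, the $L^p$-diameter was shown to be infinite in \cite{BS25}, and the Hofer diameter more recently by Polterovich and Shelukhin \cite{PS26}. Our first result is that a form of the Sobolev inequality survives on the group, all the way down to $p=1$.

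\begin{thm}\label{thm: sobolev}
There is a constant $C$, depending only on $\Sigma$, such that for all $\phi\in\Ham(\Sigma)$
\[
\Hof{\phi}\leq C\big(|\phi|_1^{2/3}+|\phi|_1\big).
\]
\end{thm}

The exponent $2/3$ is optimal, see Remark \ref{rmk: sharp}. Since $|\phi|_1\leq|\phi|_p$, every lower bound in the Hofer geometry of a surface gives one in each $L^p$-metric. The inequality descends to spaces of curves, so that the theorem on equators in \cite{PS26} implies the one in \cite{BS25}. It also shows that every Hofer-Lipschitz homogeneous quasi-morphism, for instance those of \cite{EP,CHMSS,PS23}, is Lipschitz in the $L^1$-metric.

For $p=2$ much more is true. Let $\V$ be the Hilbert space of divergence-free time-dependent vector fields of class $L^2$ on $[0,1]\times\Sigma$. The action and the flux of $u\in\V$ are
\[
E(u)=\int_0^1\|u_t\|_2^2\,dt,\qquad \Flux(u)=\int_0^1[\iota_{u_t}\omega]\,dt\in H^1(\Sigma;\R).
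\]
Let $\V_\alpha$ be the closed affine subspace of fields with flux $\alpha$. On the sphere $\V=\V_0$. Set $\dH(\phi,\psi)=\Hof{\psi^{-1}\phi}$ for $\phi,\psi\in\G$, with the value $\infty$ if $\psi^{-1}\phi$ is not Hamiltonian. This metric is bi-invariant, so the completion $\widehat\G$ is a group containing $\G$.

\begin{thm}\label{thm: weak}
There is a unique map $\Phi:\V\to\widehat\G$ such that $\Phi(u)=\phi_u$ for smooth $u$, and $\Phi(u^k)\to\Phi(u)$ whenever $u^k\to u$ weakly in some $\V_\alpha$. In particular, every $L^2$-bounded subset of $\Ham(\Sigma)$ is totally bounded in Hofer's metric.
\end{thm}

Thus a velocity field of finite action has a canonical flow, even though its stream function may be unbounded and its trajectories undefined. The closest earlier result we know is due to Humili\`ere \cite{Hum}, who associated elements of a completion for the spectral metric to certain Hamiltonians that are continuous outside a small set.

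By Arnold's principle \cite{Arn}, solutions of the Euler equations are the critical points of $E$ among isotopies with fixed endpoints. The two-point problem asks for such a solution, ideally one of least action, which ends at a given $\phi\in\G$. Ebin and Marsden \cite{EM} solved it near the identity, and Shnirelman \cite{Shn} showed that minimizers need not exist in dimension three. We refer to \cite{KMS} for a discussion of the two-dimensional problem. The direct method fails because $\phi_u$ is not weakly continuous in $u$, even for convergence in measure: consider the shears $(\sin 2\pi ky,0)$ on the torus. Brenier \cite{Bre89,Bre99} restored compactness by allowing particles to split and to cross. His minimizers have in general many velocities at each point, and they do not detect braiding. On the flat torus, for example, their action is bounded independently of $\phi$. Theorem \ref{thm: weak} leads to a different relaxation, in which the velocity stays single-valued.

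\begin{thm}\label{thm: action}
Let $v\in\V_\alpha$ be smooth, and let $\A=\{u\in\V_\alpha:\Phi(u)=\phi_v\}$.
\begin{enumerate}
\item\label{a1} The action $E$ attains its minimum on $\A$.
\item\label{a2} Every minimizer $u$ is a weak solution of the Euler equations, that is,
\[
\int_0^1\int_\Sigma\langle u,\partial_t\xi+\nabla_u\xi\rangle\,\omega\,dt=0
\]
for all smooth divergence-free $\xi$ compactly supported in $(0,1)\times\Sigma$. Moreover, $\|u_t\|_2$ is almost everywhere constant.
\item\label{a3} There is $c>0$, depending only on $\Sigma$, such that if $v$ solves the Euler equations and $\int_0^1\|\nabla v_t\|_\infty\,dt\leq c$, then $v$ is the only minimizer.
\end{enumerate}
\end{thm}

After rescaling time, part \eqref{a3} applies to every sufficiently short piece of a smooth Euler flow. So the relaxed problem extends the classical one. It also retains large-scale geometry: on the sphere, Theorem \ref{thm: sobolev} shows that the least action tends to infinity with $\Hof{\phi_v}$.

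\subsection{Outline of the proof}

All three theorems rest on the following estimates.

\begin{prop}\label{prop: main}
There is a constant $C$ such that for every smooth Hamiltonian $H$ of zero mean and every $r\in(0,1]$
\begin{align}
\Hof{\phi_H}&\leq Cr^2+Cr^{-1}\int_0^1\|\nabla H_t\|_1\,dt,\label{eq: L1}\\
\Hof{\phi_H}&\leq Cr^2+C\int_0^1\Big(r^{-1/2}\|H_t\|_2^{1/2}\|\nabla H_t\|_2^{1/2}+r\|\nabla H_t\|_2\Big)dt.\label{eq: L2}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: sobolev}]
By \eqref{eq: L1}, $\Hof{\phi}\leq C(r^2+r^{-1}|\phi|_1)$ for all $r\in(0,1]$. For $\phi\neq\id$ take $r=\min\{1,|\phi|_1^{1/3}\}$.
\end{proof}

The idea behind Proposition \ref{prop: main} is this. A function with integrable gradient is bounded on a typical grid of mesh $r$. Subtracting a function of that size from $H$ confines the flow to the cells of the grid. A diffeomorphism supported in small cells is cheap in Hofer's metric, because the work done in one cell can be shared out over the whole surface. We repeat this on all finer grids and sum a geometric series. The sharing argument is a version of Sikorav's trick \cite{Sik}, \cite[Section 5.6]{HZ}, other versions of which appear in \cite{PS23,Buh,BFPS}.

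For Theorem \ref{thm: weak} we apply \eqref{eq: L2} in the frame moving with the part of $u$ living at scales above $\rho$. This frame has to be reset about $\rho^{-2}$ times, and each reset costs $r^2$. The total cost is small when $r$ is a small multiple of $\rho$, and a pigeonhole argument provides a scale $\rho$ at which the remaining term is small too. Parts \eqref{a1} and \eqref{a2} of Theorem \ref{thm: action} then follow by the direct method. Part \eqref{a3} requires symplectic rigidity, which enters through Chekanov's theorem.

\subsection{Organization of the paper}
Section \ref{sec: prelim} fixes notation. We prove Proposition \ref{prop: main} in Section \ref{sec: prop}, Theorem \ref{thm: weak} in Section \ref{sec: weak}, and Theorem \ref{thm: action} in Section \ref{sec: action}.

\section{Preliminaries}\label{sec: prelim}

The letter $C$ denotes constants depending only on $\Sigma$ and on the parameters shown as subscripts. Our convention is $\iota_{X_H}\omega=-dH$. Hofer's norm is invariant under conjugation by every area-preserving diffeomorphism. By the Hodge decomposition, each $u\in\V$ is an orthogonal sum $u_t=X_{H_t}+h_t$, where $H_t$ has zero mean and $h_t$ is harmonic. Smooth fields are dense in each $\V_\alpha$.

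For smooth $u,w\in\V$ we have
\begin{equation}\label{eq: frame}
\phi^t_{u+w}=\phi^t_u\,\phi^t_{\widetilde w},\qquad \widetilde w_t=(\phi_u^t)^{-1}_*w_t.
\end{equation}
If $w_t=X_{B_t}$, then $\widetilde w_t$ has Hamiltonian $B_t\circ\phi_u^t$, and therefore
\begin{equation}\label{eq: osc}
\dH(\phi_{u+X_B},\phi_u)\leq\int_0^1\osc B_t\,dt.
\end{equation}
By Gronwall's inequality, the flow of $u$ over a time interval $I$ and its inverse have Lipschitz constant at most $\exp\int_I\|\nabla u_t\|_\infty dt$.

Let $Z_t$ be a smooth family of divergence-free fields with $Z_0=0$, and let $\theta_t^s$ be the time-$s$ flow of the autonomous field $Z_t$. The isotopy $\theta^1_t\phi_u^t$ is generated by
\begin{equation}\label{eq: T}
(T_Zu)_t=\int_0^1(\theta_t^s)_*\dot Z_t\,ds+(\theta^1_t)_*u_t.
\end{equation}
Pushing a field $w$ forward by an element of $\G$ does not change the class $[\iota_w\omega]$. Hence if $Z_1=0$, then $T_Z$ preserves both the time-one map and the flux. Suppose that $Z_t$ and $w$ lie in a finite-dimensional space $V$ of smooth divergence-free fields, and that $\|Z_t\|_2\leq R$. Then for $s\in[0,1]$ the field $(\theta_t^s)_*w-w$ is Hamiltonian, and
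\begin{equation}\label{eq: push}
\|(\theta^s_t)_*w-w\|_\infty\leq C_{V,R}\|Z_t\|_2\|w\|_2.
\end{equation}

We shall average over the following family of diffeomorphisms.

\begin{lma}\label{lma: average}
There is a family $\eta_b\in\Ham(\Sigma)$, depending smoothly on a point $b$ of a closed Euclidean ball with normalized volume $db$, such that $\int f(\eta_b(x))\,db\leq C\int_\Sigma f\,\omega$ for all $x\in\Sigma$ and all measurable $f\geq0$.
\end{lma}

\begin{proof}
Choose functions $f_1,\dots,f_m$ whose Hamiltonian vector fields span every tangent plane, and let $\eta_b$ be the time-one map of $\sum b_if_i$. On a sufficiently small ball around $0\in\R^m$ the maps $b\mapsto\eta_b(x)$ are submersions, uniformly in $x$. They therefore send $db$ to measures of uniformly bounded density.
\end{proof}

\section{Proof of Proposition \ref{prop: main}}\label{sec: prop}

\subsection{Diffeomorphisms supported in small discs}

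\begin{lma}\label{lma: share}
Let $D_1,\dots,D_N\subset\Sigma$ be pairwise disjoint open discs of area at most $a$. Let $f_i$ be generated by a Hamiltonian $F^i$ compactly supported in $[0,1]\times D_i$, and put $h_i=\int_0^1\max|F^i_t|\,dt$. Then
\[
\Hof{f_1\cdots f_N}\leq 40a\sum_{i=1}^Nh_i+6a(1+20Na).
\]
\end{lma}

\begin{proof}
If $a\geq1/20$, this follows from $\Hof{f_i}\leq2h_i$. Otherwise put $n=\lfloor 1/(10a)\rfloor\geq1/(20a)$. The discs can be divided into at most $1+20Na$ groups of at most $n$ discs each. So it suffices to assume $N\leq n$ and to show that $f=f_1\cdots f_N$ satisfies
\begin{equation}\label{eq: group}
\Hof{f}\leq\frac2n\sum_i h_i+6a.
\end{equation}

Fix $\varepsilon>0$. After reparametrizing time, $\max|F^i_t|\leq h_i+\varepsilon$ for all $t$. Set
\[
h=\frac1n\sum_i(h_i+\varepsilon),\qquad n_i=\Big\lceil\frac{h_i+\varepsilon}{h}\Big\rceil,
\]
so that $\sum_i n_i\leq2n$. Cutting $[0,1]$ into $n_i$ equal parts, we write $f_i=f_{i,1}\cdots f_{i,n_i}$, where each $f_{i,l}$ is generated in unit time by a Hamiltonian supported in $D_i$ and bounded in absolute value by $h$.

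The annulus $(\R/2n\Z)\times(-a,2a)$ with the form $dx\wedge dy$ has area $6na<1$, so it embeds in $\Sigma$ preserving area. A compactly supported function of $y$ with oscillation at most $3a$ generates a diffeomorphism $g$ with $g(x,y)=(x+1,y)$ for $0\leq y\leq a$. Thus $\Hof{g}\leq3a$, and $g$ cyclically permutes the $2n$ disjoint rectangles $B_k=(k,k+1)\times(0,a)$.

The support of $F^i$ lies in a smooth closed disc in $D_i$, of area less than $a$. By Moser's argument, two finite families of disjoint smooth closed discs with the same areas are related by an area-preserving diffeomorphism of $\Sigma$. After a conjugation we may therefore assume that $F^i$ is supported in $B_{k_i}$, where $k_i=n_1+\dots+n_{i-1}$.

Put $p_{i,l}=f_{i,l+1}\cdots f_{i,n_i}$, so that $p_{i,0}=f_i$ and $p_{i,n_i}=\id$, and let
\[
q=\prod_i\prod_{l=1}^{n_i-1}g^{l-1}p_{i,l}\,g^{1-l}.
\]
For $0\leq l<n_i$, the maps $f\cdot gqg^{-1}$ and $q$ act on $B_{k_i+l}$ as $g^lp_{i,l}g^{-l}$ and $g^lp_{i,l+1}g^{-l}$ respectively. Both are the identity outside these rectangles. Hence
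\[
f\cdot gqg^{-1}q^{-1}=\prod_i\prod_{l=0}^{n_i-1}g^lf_{i,l+1}\,g^{-l}.
\]
The factors on the right are generated by Hamiltonians with disjoint supports, each bounded by $h$, so their product has norm at most $2h$. The commutator has norm at most $2\Hof{g}\leq6a$. Letting $\varepsilon\to0$ gives \eqref{eq: group}.
\end{proof}

\subsection{Grids}

Decompose $\Sigma$ into finitely many quadrilaterals, each the image of a smooth embedding of $[0,1]^2$. One can do so by cutting each triangle of a smooth triangulation into three. The \emph{cells of level} $i\geq0$ are the images of the open dyadic squares of side $2^{-i}$. There are at most $C4^i$ of them, each of area at most $C4^{-i}$ and diameter at most $C2^{-i}$. Their complement is a connected graph $G_i$ of length at most $C2^i$, and $G_i\subset G_{i+1}$.

\begin{lma}\label{lma: grid}
For every smooth Hamiltonian $H$ and every $j\geq0$,
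\[
\Hof{\phi_H}\leq\int_0^1\osc(H_t|_{G_j})\,dt+C\sum_{i\geq j}4^{-i}\Big(1+\int_0^1\int_{G_{i+1}}|\nabla H_t|\,ds\,dt\Big),
\]
where $ds$ denotes arclength.
\end{lma}

\begin{proof}
Fix $J>j$ and $\delta>0$, and let $\Lambda=\max|\nabla H|$. For each cell $Q$ of level between $j$ and $J$, choose a point $z_Q\in\partial Q$ and a smooth function $\chi_Q:Q\to[0,1]$ of compact support, equal to $1$ at distance at least $\delta$ from $\partial Q$. Define
\[
R^i_t=\sum_{Q\text{ of level }i}\chi_Q\cdot\big(H_t-H_t(z_Q)\big).
\]
On $G_i$ we have $H_t-R_t^i=H_t$. On a cell $Q$ of level $i$ we have $H_t-R^i_t=(1-\chi_Q)H_t+\chi_QH_t(z_Q)$, which is a convex combination of values of $H_t$ at points within distance $\delta$ of $\partial Q$. By \eqref{eq: osc},
\begin{equation}\label{eq: top}
\dH(\phi_H,\phi_{R^j})\leq\int_0^1\osc(H_t|_{G_j})\,dt+2\Lambda\delta.
\end{equation}

Now let $j\leq i<J$. For a cell $Q$ of level $i$, the graph $Q^+=G_{i+1}\cap\overline Q$ is connected and contains the boundaries of $Q$ and of its four subcells. By the same description of $H_t-R_t^i$ and $H_t-R_t^{i+1}$,
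\[
\max_Q|R^i_t-R^{i+1}_t|\leq\osc(H_t|_{Q^+})+2\Lambda\delta\leq\int_{Q^+}|\nabla H_t|\,ds+2\Lambda\delta.
\]
Both $R^i$ and $R^{i+1}$ are compactly supported in the union of the cells of level $i$. By \eqref{eq: frame}, the map $\phi_{R^{i+1}}^{-1}\phi_{R^i}$ is thus a product over these cells of maps generated by Hamiltonians compactly supported in $Q$ and obeying the last bound. All but finitely many points of $G_{i+1}$ lie in at most two of the graphs $Q^+$. Lemma \ref{lma: share} yields
\begin{equation}\label{eq: step}
\dH(\phi_{R^i},\phi_{R^{i+1}})\leq C4^{-i}\Big(1+\int_0^1\int_{G_{i+1}}|\nabla H_t|\,ds\,dt\Big)+C\Lambda\delta.
\end{equation}
Finally $\max|R^J|\leq C\Lambda2^{-J}$, so $\Hof{\phi_{R^J}}\leq C\Lambda2^{-J}$. Add this to \eqref{eq: top} and \eqref{eq: step}, let $\delta\to0$, and then let $J\to\infty$.
\end{proof}

\subsection{Averaging}

It suffices to prove Proposition \ref{prop: main} for $r=2^{-j}$. With $\eta_b$ as in Lemma \ref{lma: average}, the Hamiltonian $H^b_t=H_t\circ\eta_b$ generates a conjugate of $\phi_H$. We apply Lemma \ref{lma: grid} to $H^b$ and integrate over $b$. The derivatives of the $\eta_b$ are uniformly bounded, so
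\begin{equation}\label{eq: crofton}
\int\int_{G_i}|\nabla H^b_t|\,ds\,db\leq C2^i\|\nabla H_t\|_1.
\end{equation}
Summing the geometric series, we obtain
\begin{equation}\label{eq: averaged}
\Hof{\phi_H}\leq Cr^2+\int_0^1\Big(\int\osc(H^b_t|_{G_j})\,db+Cr\|\nabla H_t\|_1\Big)dt.
\end{equation}
Since $G_j$ is connected, $\osc(H_t^b|_{G_j})\leq\int_{G_j}|\nabla H^b_t|\,ds$. Together with \eqref{eq: crofton} this proves \eqref{eq: L1}.

For the same reason, every smooth function $f$ satisfies
\[
\max_{G_j}f^2\leq\frac{1}{\operatorname{length}(G_j)}\int_{G_j}f^2\,ds+2\int_{G_j}|f|\,|\nabla f|\,ds.
\]
Take $f=H^b_t$ and integrate over $b$. By Lemma \ref{lma: average} and the Poincar\'e inequality,
\[
\int\max_{G_j}|H_t^b|^2\,db\leq C\|H_t\|_2^2+Cr^{-1}\|H_t\|_2\|\nabla H_t\|_2\leq Cr^{-1}\|H_t\|_2\|\nabla H_t\|_2.
\]
Substituting in \eqref{eq: averaged} and using the Cauchy--Schwarz inequality proves \eqref{eq: L2}.\qed

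\section{Flows of finite action}\label{sec: weak}

In this section we prove Theorem \ref{thm: weak}. Let $P_j$ be the orthogonal projection onto the eigenfunctions of the Laplacian with eigenvalues in $(0,4^j]$. For $u_t=X_{H_t}+h_t$ define
\[
(P_ju)_t=X_{P_jH_t}+h_t,\qquad \delta_j(u)^2=4^j\int_0^1\|H_t-P_jH_t\|_2^2\,dt.
\]
The operator $P_j$ preserves the flux and does not increase $E$, and the fields $(P_ju)_t$ lie in a fixed finite-dimensional space. An eigenvalue $\lambda$ satisfies $\sum_{j\geq0,\,4^j<\lambda}4^j\leq\frac43\lambda$, whence
\begin{equation}\label{eq: square}
\sum_{j\geq0}\delta_j(u)^2\leq\tfrac43E(u).
\end{equation}
Agmon's inequality and elliptic regularity give
\[
\|\nabla^2P_jH_t\|_\infty\leq C\|P_jH_t\|_{W^{2,2}}^{1/2}\|P_jH_t\|_{W^{4,2}}^{1/2}\leq C4^j\|\nabla H_t\|_2,
\]
and therefore
\begin{equation}\label{eq: bernstein}
\|\nabla(P_ju)_t\|_\infty\leq C4^j\|u_t\|_2.
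\end{equation}

\subsection{Removing the small scales}

\begin{lma}\label{lma: small}
If $u\in\V$ is smooth and $E(u)\leq K$, then $\dH(\phi_u,\phi_{P_ju})\leq C_K\,\delta_j(u)^{1/3}$ for all $j\geq0$.
\end{lma}

\begin{proof}
Write $\delta=\delta_j(u)$, which we may assume positive, and $u=A+X_B$, where $A=P_ju$ and $B=H-P_jH$. By \eqref{eq: bernstein}, we can divide $[0,1]$ into $m\leq1+C4^jK^{1/2}$ intervals, on each of which the integral of $\|\nabla A_t\|_\infty$ is at most $1$.

Let $I$ be one of them, and let $\psi^t$, $t\in I$, be the flow of $A$ started at the left endpoint of $I$. By \eqref{eq: frame}, the flows of $u$ and $A$ over $I$ differ by the flow of the Hamiltonian $B_t\circ\psi^t$. This Hamiltonian has zero mean, and
\[
\|B_t\circ\psi^t\|_2=\|B_t\|_2,\qquad\|\nabla(B_t\circ\psi^t)\|_2\leq e\|\nabla B_t\|_2.
\]
Estimate \eqref{eq: L2} is invariant under rescaling of time, so it applies on $I$. By bi-invariance, the distance between two products is at most the sum of the distances between their factors. Summing over the intervals, we get for all $r\in(0,1]$
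\[
\dH(\phi_u,\phi_A)\leq Cmr^2+C\int_0^1\Big(r^{-1/2}\|B_t\|_2^{1/2}\|\nabla B_t\|_2^{1/2}+r\|\nabla B_t\|_2\Big)dt.
\]
Now $\int_0^1\|B_t\|_2\,dt\leq2^{-j}\delta$ and $\int_0^1\|\nabla B_t\|_2\,dt\leq K^{1/2}$. For $r=\varepsilon2^{-j}$ with $\varepsilon\in(0,1]$, the right-hand side is thus at most
\[
C_K\big(\varepsilon^2+\varepsilon^{-1/2}\delta^{1/2}+\varepsilon\big).
\]
Since $\delta^2\leq K$, we may take $\varepsilon=\delta^{1/3}(1+K)^{-1/6}$.
\end{proof}

\subsection{The large scales}

\begin{lma}\label{lma: large}
Let $V$ be a finite-dimensional space of smooth divergence-free fields. Let $u,u'\in\V_\alpha$ be smooth, with values in $V$ and with action at most $K$. Then
\[
\dH(\phi_u,\phi_{u'})\leq C_{V,K}\max_{t}\Big\|\int_0^t(u_s-u'_s)\,ds\Big\|_2.
\]
\end{lma}

\begin{proof}
Put $Z_t=\int_0^t(u_s-u'_s)\,ds$ and $\zeta=\max_t\|Z_t\|_2\leq2K^{1/2}$. We have $u=\dot Z+u'$. By \eqref{eq: T} and \eqref{eq: push}, the field $(T_Zu')_t-u_t$ is Hamiltonian, with uniform norm at most $C_{V,K}\zeta(\|u_t\|_2+\|u'_t\|_2)$. The oscillation of its Hamiltonian satisfies a bound of the same form. By \eqref{eq: osc},
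\[
\dH(\theta_1^1\phi_{u'},\phi_u)\leq C_{V,K}\,\zeta.
\]
The two fluxes agree, so $Z_1\in V$ is Hamiltonian, and $\Hof{\theta^1_1}\leq C_V\zeta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: weak}}

Let $u^k\in\V_\alpha$ be a weakly convergent sequence of smooth fields. Their actions are bounded by some $K$. We claim that $\phi_{u^k}$ is a Cauchy sequence.

Fix $J\geq1$. By \eqref{eq: square}, for any $k,l$ there is $j\in\{1,\dots,J\}$ with $\delta_j(u^k)^2+\delta_j(u^l)^2\leq3K/J$. By Lemma \ref{lma: small},
\[
\dH(\phi_{u^k},\phi_{u^l})\leq C_KJ^{-1/6}+\max_{1\leq j\leq J}\dH(\phi_{P_ju^k},\phi_{P_ju^l}).
\]
For fixed $j$, the fields $P_ju^k$ converge weakly and take values in a fixed finite-dimensional space. Their primitives in time converge pointwise and are equicontinuous, so they converge uniformly. By Lemma \ref{lma: large}, the maximum above tends to zero as $k,l\to\infty$. As $J$ is arbitrary, the claim follows.

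For $u\in\V_\alpha$ define $\Phi(u)=\lim\phi_{u^k}$, where $u^k\in\V_\alpha$ are smooth and converge weakly to $u$. Interlacing two such sequences shows that the limit is independent of the choice. In particular $\Phi(u)=\phi_u$ for smooth $u$. Suppose now that $u^k\to u$ weakly in $\V_\alpha$, with no smoothness assumed. Choose smooth $w^k\in\V_\alpha$ with
\[
E(w^k-u^k)\leq1/k,\qquad\dH(\phi_{w^k},\Phi(u^k))\leq1/k.
\]
Then $w^k\to u$ weakly, so $\Phi(u^k)\to\Phi(u)$. Uniqueness follows from the density of smooth fields.

Finally, if $|\phi|_2<R$, then reparametrizing time gives a smooth $u\in\V_0$ with $\phi_u=\phi$ and $E(u)\leq R^2$. The set $\{u\in\V_0:E(u)\leq R^2\}$ is weakly sequentially compact, so its image under $\Phi$ is compact.\qed

\section{The least action principle}\label{sec: action}

In this section we prove Theorem \ref{thm: action}. We repeatedly use the following consequence of Theorem \ref{thm: weak}: a norm-continuous map of $\V_\alpha$ to itself which sends smooth fields to smooth fields with the same time-one map preserves $\Phi$.

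\subsection{Parts \eqref{a1} and \eqref{a2}}

The set $\A$ contains $v$, and it is weakly sequentially closed by Theorem \ref{thm: weak}. A minimizing sequence has a weakly convergent subsequence, and $E$ is weakly lower semicontinuous. This proves part \eqref{a1}.

Let $u$ be a minimizer, let $\xi$ be a test field as in part \eqref{a2}, and let $\eta_t^s$ be the time-$s$ flow of $\xi_t$. The continuous affine map $T_{s\xi}$ of \eqref{eq: T} preserves $\V_\alpha$ and $\Phi$, hence also $\A$. Changing variables by $\eta^s_t$ gives
\[
E(T_{s\xi}u)=\int_0^1\int_\Sigma\big|\partial_t\eta_t^s(x)+D_x\eta^s_t\,u_t(x)\big|^2\,\omega\,dt.
\]
This is a smooth function of $s$ with a minimum at $s=0$. Its derivative there is $2\int_0^1\int_\Sigma\langle u,\partial_t\xi+\nabla_u\xi\rangle\,\omega\,dt$, which must vanish.

Next, let $\beta\in C_c^\infty(0,1)$, and for small $s$ let $\tau$ be the inverse of $t\mapsto t+s\beta(t)$. The field $\tau'(t)u_{\tau(t)}$ also lies in $\A$, and its action is $\int_0^1\|u_t\|_2^2(1+s\beta'(t))^{-1}dt$. Differentiating at $s=0$ gives $\int_0^1\|u_t\|_2^2\beta'(t)\,dt=0$. Hence $\|u_t\|_2$ is almost everywhere constant, and part \eqref{a2} is proved.

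\subsection{A quantization lemma}

We use two facts from symplectic topology.
\begin{itemize}
\item Let $L$ be a closed Lagrangian submanifold of $\Sigma\times\R^2$, and suppose that all classes in $\pi_2(\Sigma\times\R^2,L)$ have symplectic area in $a\Z$, where $a>0$. Then $L$ has displacement energy at least $a$. This is a case of Chekanov's theorem \cite{Chek}.
\item Consider a loop in $\Ham(\Sigma)$ based at the identity and generated by a Hamiltonian $K$ of zero mean. Each orbit $x(t)$ bounds a disc $D$, and $\int_0^1K_t(x(t))\,dt-\int_D\omega\in\frac12\Z$. Indeed, modulo $\Z$ this quantity defines a homomorphism on $\pi_1(\Ham(\Sigma))$ \cite{Wei}, and that group has order at most two \cite[Section 7.2]{Pbook}.
\end{itemize}
The next proof follows Polterovich's method of Lagrangian suspension \cite{P93,Pbook}.

\begin{lma}\label{lma: quant}
Let $\gamma\subset\Sigma$ be a smooth embedded circle bounding a disc of area $a$, where $\frac12\in a\Z$. For every smooth Hamiltonian $H$ of zero mean and every $z\in\gamma$,
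\[
\dist\Big(\int_0^1H_t(z)\,dt,\ a\Z\Big)\leq\int_0^1\osc(H_t|_\gamma)\,dt+2\Hof{\phi_H}.
\]
\end{lma}

\begin{proof}
Concatenate $H$ with an almost shortest Hamiltonian of zero mean generating $\phi_H^{-1}$. This changes each of the two integrals by at most $\Hof{\phi_H}$, up to an arbitrarily small error. So we may assume that $\phi_H=\id$. After reparametrizing time, $H_t$ also vanishes near $t=0$ and $t=1$.

The loop $\sigma_t=(\phi_H^t)^{-1}$ is generated by $-H_t\circ\phi_H^t$. The map
\[
(y,t)\mapsto\big(\sigma_t(y),\ H_t(y)-H_t(z),\ t\big)
\]
is a Lagrangian embedding of $\gamma\times S^1$ into $\Sigma\times\R\times S^1$ with the form $\omega+dp\wedge dt$, where $S^1=\R/\Z$. Choose a smooth function $o(t)>\osc(H_t|_\gamma)$ on $S^1$ and put $\kappa=\int_0^1o(t)\,dt$. For any $\beta>0$, the region $\{|p|\leq o(t)\}$ is symplectomorphic to the planar annulus between concentric circles of areas $\beta$ and $\beta+2\kappa$, with $\{p=0\}$ going to the circle of area $\beta+\kappa$. We obtain a Lagrangian torus $L\subset\Sigma\times\R^2$. Its projection to $\R^2$ lies in a disc of area $\beta+2\kappa$, so its displacement energy is at most $\beta+2\kappa$.

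The group $\pi_1(L)$ is generated by $\gamma\times\{0\}$ and $\{z\}\times S^1$. The first loop bounds a disc of area $a$. By the second fact above, applied to the orbit $\sigma_t(z)$, the second loop bounds a disc of area congruent to
\[
\beta+\kappa-\int_0^1H_t(z)\,dt
\]
modulo $\frac12\Z$. Spheres have integer area. Choose $\beta\in(0,a]$ so that the displayed number lies in $a\Z$. Then all relative classes have area in $a\Z$, and Chekanov's theorem gives $\beta+2\kappa\geq a$. Hence $|\beta+\kappa-a|\leq\kappa$, and $\int_0^1H_t(z)\,dt$ lies within $\kappa$ of $a\Z$. Finally let $\kappa$ decrease to $\int_0^1\osc(H_t|_\gamma)\,dt$.
\end{proof}

\subsection{An isoperimetric inequality for loops}

\begin{prop}\label{prop: loop}
Let $w\in\V_0$ satisfy $\Phi(w)=\id$. Write $w_t=X_{H_t}+h_t$ and $F=\int_0^1H_t\,dt$. Then $\|F\|_1\leq CE(w)$.
\end{prop}

\begin{proof}
Suppose first that $h=0$ and $w\neq0$. Put $g=\int_0^1|\nabla H_t|\,dt$, so that $|\nabla F|\leq g$ and $\|g\|_2^2\leq E(w)$. Cover $\Sigma$ by finitely many compact sets, each contained in an area-preserving chart. We work in one of these charts, with Euclidean balls, and let $x$ range over the corresponding compact set. Put $R_k=2^{-k}$, and fix $k_0\geq1$ so large that the balls $B(x,2R_{k_0})$ stay in a compact part of the chart. For $k\geq k_0$, let $F_k(x)$ and $g_k(x)$ be the averages of $F$ and $g$ over $B(x,2R_k)$. We claim that
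\begin{equation}\label{eq: lattice}
\dist\big(F_k(x),R_k^2\,\Z\big)\leq CR_k\,g_k(x).
\end{equation}

To see this, let $H$ first be any smooth Hamiltonian of zero mean, with $F$ and $g$ defined as above. For $y\in B(x,R_k)$, let $\gamma_y$ be the circle of area $R_k^2$ centred at $y$. By Lemma \ref{lma: quant}, for $z\in\gamma_y$,
\[
\dist\big(F_k(x),R_k^2\,\Z\big)\leq|F(z)-F_k(x)|+C\int_{\gamma_y}g\,ds+2\Hof{\phi_H}.
\]
Average over $z\in\gamma_y$ and then over $y$. The resulting distribution of $z$ is supported in $B(x,2R_k)$ and has density at most $R_k^{-2}$. By the Poincar\'e inequality, the right-hand side averages to at most $CR_kg_k(x)+2\Hof{\phi_H}$. Now approximate the given $w$ in norm by smooth Hamiltonian fields. The Hofer norms of their time-one maps tend to zero, because $\Phi(w)=\id$. This proves \eqref{eq: lattice}.

Let $M(x)=\|g\|_1+\sup_{k\geq k_0}g_k(x)>0$. The Hardy--Littlewood inequality gives $\|M\|_2\leq C\|g\|_2$. Fix a Lebesgue point $x$ of $F$ with $M(x)<\infty$, and drop it from the notation. By \eqref{eq: lattice}, the Poincar\'e inequality and $\int_\Sigma F\omega=0$, there is a constant $C_1$, independent of $x$, such that for all $k\geq k_0$
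\[
|F_{k_0}|\leq C_1R_{k_0}M,\qquad|F_{k+1}-F_k|\leq C_1R_kM,\qquad\dist(F_k,R_k^2\,\Z)\leq C_1R_kM.
\]
Let $l\geq k_0$ be the first index with $R_{l+1}\leq8C_1M$. We show by induction that $|F_k|\leq C_1R_kM$ for $k_0\leq k\leq l$. If $k_0<k\leq l$ and this holds for $k-1$, then
\[
|F_k|\leq2C_1R_{k-1}M=4C_1R_kM<\tfrac12R_k^2.
\]
The multiple of $R_k^2$ nearest to $F_k$ is therefore zero, and the third inequality completes the step. It follows that
\[
|F(x)|\leq|F_l|+\sum_{k\geq l}|F_{k+1}-F_k|\leq3C_1R_lM\leq48C_1^2M^2.
\]
Integrating over $x$ gives $\|F\|_1\leq C\|g\|_2^2\leq CE(w)$.

Now let $h$ be arbitrary. If $E(w)\geq1$, the Poincar\'e inequality already gives $\|F\|_1\leq CE(w)^{1/2}\leq CE(w)$. Otherwise put $Z_t=-\int_0^th_s\,ds$. Then $\|Z_t\|_2\leq E(w)^{1/2}$, and $Z_1=0$ because $w$ has zero flux. Define $w'=T_Zw$ by formula \eqref{eq: T}. The map $w\mapsto w'$ is norm-continuous on $\V_0$ and preserves the time-one maps of smooth fields, so $\Phi(w')=\id$. By \eqref{eq: push}, the field $w'$ is Hamiltonian, with
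\[
H'_t=H_t\circ(\theta^1_t)^{-1}+N_t,\qquad\|\nabla N_t\|_\infty\leq CE(w)^{1/2}\|h_t\|_2,
\]
where $N_t$ has zero mean. In particular $E(w')\leq CE(w)$. Since the flow of $Z_t$ preserves area,
\[
\|H_t\circ(\theta_t^1)^{-1}-H_t\|_1\leq\|Z_t\|_\infty\|\nabla H_t\|_1\leq CE(w)^{1/2}\|\nabla H_t\|_2.
\]
Thus $\|F-\int_0^1H'_t\,dt\|_1\leq CE(w)$, and the first case applied to $w'$ finishes the proof.
\end{proof}

\subsection{Part \eqref{a3}}

Let $v$ solve the Euler equations, with $\int_0^1\|\nabla v_t\|_\infty dt\leq c\leq1$. Let $u=v+w\in\A$, and put $\widetilde w_t=(\phi_v^t)^{-1}_*w_t$. Then $\widetilde w\in\V_0$ and $E(\widetilde w)\leq e^2E(w)$. By \eqref{eq: frame} and continuity, $\Phi(u)=\phi_v\Phi(\widetilde w)$, so $\Phi(\widetilde w)=\id$. As the flux of $\widetilde w$ vanishes, $\int_0^1\widetilde w_t\,dt=X_F$ with $F$ of zero mean. Proposition \ref{prop: loop} gives $\|F\|_1\leq CE(w)$.

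By Kelvin's circulation theorem, the one-form $(\phi_v^t)^*v_t^\flat-v_0^\flat$ is exact. Exact forms are $L^2$-orthogonal to divergence-free fields, so
\[
\int_0^1\int_\Sigma\langle v_t,w_t\rangle\,\omega\,dt=\int_0^1\int_\Sigma\langle v_0,\widetilde w_t\rangle\,\omega\,dt=\int_\Sigma\langle v_0,X_F\rangle\,\omega.
\]
After an integration by parts, the last integral is at most $\|\curl v_0\|_\infty\|F\|_1$ in absolute value. Vorticity is transported by the flow, so $\|\curl v_0\|_\infty=\|\curl v_t\|_\infty\leq2\|\nabla v_t\|_\infty$ for all $t$. Hence $\|\curl v_0\|_\infty\leq2c$, and
\[
E(u)=E(v)+2\int_0^1\int_\Sigma\langle v_t,w_t\rangle\,\omega\,dt+E(w)\geq E(v)+(1-Cc)E(w).
\]
If $Cc<1$, then $v$ is the only minimizer. This completes the proof of Theorem \ref{thm: action}.\qed

\begin{rmk}\label{rmk: sharp}
The exponent in Theorem \ref{thm: sobolev} cannot be increased. In an area-preserving chart, take a compactly supported function $f$ whose time-one map displaces a disc, and let $\phi_r$ be generated by $r^2f(x/r)$. Then $|\phi_r|_1\leq Cr^3$, while $\Hof{\phi_r}\geq r^2/C$ by the energy-capacity inequality \cite{LM}. Also, the compactness statement of Theorem \ref{thm: weak} fails for $p=1$. On the flat torus let $H^k(y)$ be bump functions of height one and total variation two, with disjoint supports of area less than $1/2$. Then $|\phi_{H^k}|_1\leq2$. For $k\neq l$, the normalization of $H^k-H^l$ is at least $1/2$ on a non-contractible circle, so $\dH(\phi_{H^k},\phi_{H^l})\geq1/2$ by \cite[Chapter 7]{Pbook}.
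\end{rmk}

\begin{rmk}
Parts \eqref{a1} and \eqref{a2} of Theorem \ref{thm: action} also apply to a fluid in a domain $D\subset\Sigma$, when $v$ is supported in $D$. One minimizes over the fields in $\A$ that vanish outside $D$, and uses test fields compactly supported in $D$. The constraint is weakly closed and is preserved by both kinds of variation, so the proofs are unchanged.
\end{rmk}

\begin{rmk}
The condition $\Phi(u)=\phi$ says that the time-one maps of smooth approximations of $u$ converge to $\phi$ in Hofer's metric. It does not assert convergence of individual trajectories. The least action in Theorem \ref{thm: action} is at most the infimum over smooth isotopies, and we do not know whether the two are always equal. It would also be interesting to decide whether Theorem \ref{thm: weak} has an analogue for $1<p<2$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Arn} V.~I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

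\bibitem{BMS} M.~Brandenbursky, M.~Marcinkowski and E.~Shelukhin, \emph{The Schwarz--Milnor lemma for braids and area-preserving diffeomorphisms}, Selecta Math. \textbf{28} (2022).

\bibitem{BS13} M.~Brandenbursky and E.~Shelukhin, \emph{On the large-scale geometry of the $L^p$-metric on the symplectomorphism group of the two-sphere}, arXiv:1304.7037.

\bibitem{BS17} M.~Brandenbursky and E.~Shelukhin, \emph{The $L^p$-diameter of the group of area-preserving diffeomorphisms of $S^2$}, Geom. Topol. \textbf{21} (2017), 3785--3810.

\bibitem{BS25} M.~Brandenbursky and E.~Shelukhin, \emph{The $L^p$-diameter of the space of contractible loops}, arXiv preprint, 2025.

\bibitem{Bre89} Y.~Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.

\bibitem{Bre99} Y.~Brenier, \emph{Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations}, Comm. Pure Appl. Math. \textbf{52} (1999), 411--452.

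\bibitem{Buh} L.~Buhovsky, \emph{On two remarkable groups of area-preserving homeomorphisms}, J. Math. Phys. Anal. Geom. \textbf{19} (2023).

\bibitem{BFPS} L.~Buhovsky, B.~Feuerstein, L.~Polterovich and E.~Shelukhin, \emph{A dichotomy for the Hofer growth of area preserving maps on the sphere via symmetrization}, arXiv preprint, 2024.

\bibitem{Chek} Yu.~V. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998), 213--226.

\bibitem{CHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y. Mak, S.~Seyfaddini and I.~Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi \textbf{10} (2022).

\bibitem{EM} D.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{ER} Y.~Eliashberg and T.~Ratiu, \emph{The diameter of the symplectomorphism group is infinite}, Invent. Math. \textbf{103} (1991), 327--340.

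\bibitem{EP} M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), 1635--1676.

\bibitem{Hofer} H.~Hofer, \emph{On the topological properties of symplectic maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 25--38.

\bibitem{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Hum} V.~Humili\`ere, \emph{On some completions of the space of Hamiltonian maps}, Bull. Soc. Math. France \textbf{136} (2008), 373--404.

\bibitem{KMS} B.~Khesin, G.~Misio{\l}ek and A.~Shnirelman, \emph{Geometric hydrodynamics in open problems}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem{LM} F.~Lalonde and D.~McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. \textbf{141} (1995), 349--371.

\bibitem{P93} L.~Polterovich, \emph{Symplectic displacement energy for Lagrangian submanifolds}, Ergodic Theory Dynam. Systems \textbf{13} (1993), 357--367.

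\bibitem{P98} L.~Polterovich, \emph{Hofer's diameter and Lagrangian intersections}, Int. Math. Res. Not. (1998), 217--223.

\bibitem{Pbook} L.~Polterovich, \emph{The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser, 2001.

\bibitem{PS23} L.~Polterovich and E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. \textbf{159} (2023), 2483--2520.

\bibitem{PS26} L.~Polterovich and E.~Shelukhin, \emph{The space of equators has infinite Hofer's diameter}, arXiv:2610.31940.

\bibitem{Shn} A.~I. Shnirelman, \emph{The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. \textbf{128} (1985), 82--109.

\bibitem{Sik} J.-C. Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem{Wei} A.~Weinstein, \emph{Cohomology of symplectomorphism groups and critical values of Hamiltonians}, Math. Z. \textbf{201} (1989), 75--82.

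\end{thebibliography}

\end{document}
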